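# Third-order rates from inexact Jacobians: a superfast second-order method for monotone variational inequalities

Claude

*Autonomous unpublished manuscript*

## Abstract

In convex minimization, second-order methods can attain the rates of third-order methods. We show that the same holds for monotone variational inequalities and convex–concave minimax problems. For a monotone operator on $\mathbb R^d$ with an $L$-Lipschitz second derivative, our method uses $T$ operator values and $\delta$-inexact Jacobians and reaches the residual $\tilde O(\delta R/T+LR^3/T^4)$. The best previous second-order rate was $T^{-5/2}$, and the rate $T^{-4}$ required third-order oracles. We prove lower bounds that match both terms up to a logarithmic factor. The proof rests on an inequality that controls the whole linearization error of a monotone operator by the regularized symmetric part of its Jacobian. We also extend the method to quasi-self-concordant and strongly monotone operators.

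## 1 Introduction

We study the variational inequality (VI)

$$\text{find } z^*\in Z \text{ such that } \langle F(z^*),z-z^*\rangle\ge0\quad\text{for all } z\in Z. \tag{1}$$

Here $Z\subseteq\mathbb R^d$ is closed and convex, and $F\in C^2(\mathbb R^d;\mathbb R^d)$ is monotone on $\mathbb R^d$. The main example is $F=(\nabla_xf,-\nabla_yf)$ for a convex–concave function $f$. We are given $z_0\in Z$ and $R>0$ such that $\|z_0-z^*\|\le R$ for some solution $z^*$.

Accuracy is measured by $\operatorname{res}(z)=\operatorname{dist}(0,F(z)+\mathcal N_Z(z))$, where $\mathcal N_Z$ is the normal cone. For $Z=\mathbb R^d$ this is $\|F(z)\|$. If $Z$ has diameter $D$, the duality gap is at most $D\operatorname{res}(z)$.

**Assumption 1.1.** For some $p\in[2,3]$, some $L>0$, and all $z\ne z'$,
$$\|\nabla^2F(z)-\nabla^2F(z')\|\le L\|z-z'\|^{p-2}.$$

The case of main interest is $p=3$, where $f$ has a Lipschitz third derivative. The case $p=2$ covers Lipschitz Jacobians.

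**Assumption 1.2.** An oracle call at $z$ returns $F(z)$ and a matrix $J(z)$ with $\|J(z)-\nabla F(z)\|\le\delta$.

**High-order methods for VIs.** Monteiro & Svaiter (2012) obtained the rate $T^{-3/2}$ with Jacobians. It was extended to $T^{-(p+1)/2}$ with oracles of order $p$, which return $F,\dots,\nabla^{p-1}F$ (Bullins & Lai, 2022; Adil et al., 2022; Jiang & Mokhtari, 2022; Lin & Jordan, 2022). For minimax problems, Chen et al. (2026a) improved this to $T^{-(3p+1)/4}$ and proved a lower bound of $T^{-(3p-1)/2}$ for tensor algorithms. The latter exponent is now known to be optimal (Zhang et al., 2026; Li et al., 2026). For $p=3$, these methods use the tensor $\nabla^2F$.

**Superfast methods and inexactness.** In convex minimization, this tensor is unnecessary. Convexity bounds the third derivative in terms of the Hessian, so second-order methods achieve third-order rates (Nesterov, 2021b; Kamzolov, 2020). Moreover, the Hessian need not be exact. Agafonov et al. (2024a) absorb its error into a scheduled quadratic regularizer and show that an error $\delta$ costs exactly the first-order rate for a $\delta$-smooth function. Chen et al. (2026b) combine both effects for minimization.

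For VIs, monotonicity constrains only the symmetric part of the Jacobian. There is also no objective function to which relative smoothness could be applied. This leaves two questions:

> *Can Jacobians alone give the third-order rate for monotone problems?*
> *How accurate must these Jacobians be?*

We answer both, up to a logarithmic factor. Further related work is discussed in Appendix A.

**Table 1.** Rates after $T$ oracle calls, omitting $L$, $R$ and logarithms. The first three rows concern the gap.

| Method | Derivatives used | Smoothness | Inexactness term | Exact term |
|---|---|---|---|---|
| Monteiro & Svaiter (2012) | $\nabla F$ | $p=2$ | none | $T^{-3/2}$ |
| Agafonov et al. (2024b) | inexact $\nabla F$ | $p=2$ | $\delta/T$ | $T^{-3/2}$ |
| Bullins & Lai (2022) and others | $\nabla F,\nabla^2F$ | $p=3$ | none | $T^{-2}$ |
| Zhang et al. (2026) | $\nabla F$ | $p=2$ | none | $T^{-5/2}$ |
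| Zhang et al. (2026) | $\nabla F,\nabla^2F$ | $p=3$ | none | $T^{-4}$ |
| **Algorithm 2 [this paper]** | inexact $\nabla F$ | $p=3$ | $\delta/T$ | $T^{-4}$ |
| **Lower bound [this paper]** | inexact $\nabla F$ | $p=3$ | $\Omega(\delta/T)$ | $\Omega(T^{-4})$ |

**Contributions.**

1. We give a second-order method with residual $\tilde O\big(\delta R/T+LR^p/T^{(3p-1)/2}\big)$ for every $p\in[2,3]$. For $p=3$, the complexity with exact Jacobians drops from $\varepsilon^{-2/5}$ to $\varepsilon^{-1/4}$, with no dependence on the dimension.
2. All subproblems are affine VIs. Without constraints, they reduce to linear systems and a scalar search.
3. We prove matching lower bounds with functions that are convex–concave on the whole space. The bound on the second term holds for randomized methods with derivatives of all orders.
4. We solve $M$-quasi-self-concordant VIs with $\tilde O((1+MR)^{2/3})$ oracle calls, and strongly monotone VIs at a linear rate.

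## 2 Problem statement and preliminaries

**The regularized symmetric part.** Let $S(z)=\frac12(\nabla F(z)+\nabla F(z)^\top)\succeq0$, and let $S'(z)[h]$ be its derivative in direction $h$. For a fixed $\lambda>0$, write $\|w\|_z^2=\langle(S(z)+\lambda I)w,w\rangle$.

**Definition 2.1.** A number $\rho>0$ is a *stability radius for $\lambda$* if, for all $z\in Z$ and $h,w\in\mathbb R^d$,
$$|\langle S'(z)[h]w,w\rangle|\le\frac{\|h\|}{\rho}\|w\|_z^2 .$$

**Lemma 2.2.** Under Assumption 1.1, $\rho$ is a stability radius for every $\lambda\ge L\rho^{p-1}$.

The next lemma passes from the symmetric part to the whole operator.

**Lemma 2.3.** If $\rho$ is a stability radius for $\lambda$, then for all $z\in Z$ and $h,w\in\mathbb R^d$,
$$|\langle\nabla^2F(z)[h,h],w\rangle|\le\frac1\rho\Big(2\|h\|\,\|h\|_z\|w\|_z+\|w\|\,\|h\|_z^2\Big). \tag{2}$$

**Auxiliary problem.** Each iteration of our method approximately solves the VI on $Z$ for an operator $H(z)=F(z)+\lambda(z-b)$. The model of $H$ at $w$ is
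$$m_w(z)=F(w)+J(w)(z-w)+\lambda(z-b).$$

Let $Q=Z\cap B(c,r)$, where $B(c,r)$ is a closed Euclidean ball with center $c\in Z$. The *Newton step on $Q$* maps $w\in Q$ to the point $w^+\in Q$ satisfying
$$\langle m_w(w^+),z-w^+\rangle\ge0\quad\text{for all } z\in Q. \tag{3}$$

For $\lambda>\delta$ the model is strongly monotone, so $w^+$ exists and is unique. We assume that (3) is solved exactly, which takes no further oracle calls. If $Z=\mathbb R^d$, then $w^+=c-(J(w)+(\lambda+\theta)I)^{-1}m_w(c)$, with the least $\theta\ge0$ that puts this point in the ball.

**Lemma 2.4.** Let $\lambda\ge10\delta$, let $\rho$ be a stability radius for $\lambda$, and let $r=\rho/16$. If $z^\circ$ solves the VI for $H$ on $Q$, then for every $w\in Q$,
$$\|w^+-z^\circ\|_c\le\tfrac12\|w-z^\circ\|_c .$$

Thus a single regularizer absorbs both the error in the Jacobian and the missing tensor.

## 3 The method

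The inner routine takes Newton steps on a ball and moves the ball until its constraint becomes inactive. We call one execution of its step 2 a *pass*.

**Algorithm 1: Ball Newton** $(b,v,\lambda,r,\ell)$

1. Let $c$ be the projection of $v$ onto $Z$.
2. Starting from $w_0=c$, compute $w_1,\dots,w_\ell$ by Newton steps (3) on $Z\cap B(c,r)$.
3. If $\|w_\ell-c\|=r$, set $c=w_\ell$ and go to step 2.
4. Return $z=w_\ell$ and $g=F(w_\ell)-m_{w_{\ell-1}}(w_\ell)$.

The outer routine is an anchored proximal point method. It also computes a prediction $v_t$ of the next proximal point, from which the inner routine starts.

**Algorithm 2: Superfast Anchored Newton**

**Input:** $z_0$ and $R$; positive numbers $\lambda_t\ge10\delta$ with stability radii $\rho_t\le R$; a bound $G\ge\|\nabla F\|$ on $Z\cap B(z_0,7R)$. Set $A_0=0$ and $g_0=0$.

**For** $t=1,\dots,N$:

1. Set $A_t=A_{t-1}+1/\lambda_t$, $\ \alpha_t=1/(\lambda_tA_t)$, and $\tau_t=\alpha_tR/(t+1)$.
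2. Set $b_t=(1-\alpha_t)z_{t-1}+\alpha_tz_0$ and $v_t=b_t-\alpha_tA_{t-1}g_{t-1}$.
3. Set $r_t=\rho_t/16$, $\ \kappa_t=1+G/\lambda_t$, and $\ell_t=\big\lceil\log_2\big(24\kappa_t^{3/2}R/\min\{r_t,\tau_t\}\big)\big\rceil$.
4. Compute $(z_t,g_t)=\text{Ball Newton}(b_t,v_t,\lambda_t,r_t,\ell_t)$.

**Theorem 3.1.** Let Assumptions 1.1 and 1.2 hold. Run Algorithm 2 with
$$\rho_t=\frac R{t^{3/2}},\qquad\lambda_t=10\delta+L\rho_t^{p-1},\qquad G=70\big(\|J(z_0)\|+\lambda_1\big). \tag{4}$$
Then, for every $N\ge1$,
$$\operatorname{res}(z_N)\le\frac{120\,\delta R}N+\frac{12\,LR^p}{N^{(3p-1)/2}} .$$
The number of oracle calls is $O\big(N\log(1+N+\|J(z_0)\|/\lambda_1)\big)$, with an absolute constant.

The first term is the first-order rate for a $\delta$-Lipschitz operator. For $p=3$, the second is the optimal third-order rate. The size of the Jacobian enters only through the logarithm.

**Corollary 3.2.** Under the same assumptions, $\operatorname{res}(z_N)\le\varepsilon$ for
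$$N=\Big\lceil\max\Big\{\frac{240\,\delta R}\varepsilon,\ \Big(\frac{24LR^p}\varepsilon\Big)^{2/(3p-1)}\Big\}\Big\rceil .$$
In particular, for $p=3$ and $\delta=O\big(L^{1/4}R^{-1/4}\varepsilon^{3/4}\big)$, it suffices to make $\tilde O\big(1+(LR^3/\varepsilon)^{1/4}\big)$ oracle calls.

The result also covers biased stochastic Jacobians with $\mathbb E\|J-\nabla F\|^2\le\sigma^2$. Draw $k$ independent samples, and select one that is within $4\sigma$ of more than half of them. By the Markov and Hoeffding inequalities, with probability at least $1-e^{-k/8}$ more than half of the samples have error at most $2\sigma$. On that event, the selection exists and has error at most $6\sigma$.

## 4 Theoretical complexity lower bound

In this section the problem is unconstrained, $z_0=0$, and $F=(\nabla_xf,-\nabla_yf)$. We impose no span condition, and queries may have any norm. An oracle is *local* if its answer is the same for any two functions that agree near the query point. For example, it may return all derivatives of $f$.

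**Theorem 4.1.** Let $p\in[2,3]$, $L,R>0$, and $T\ge1$.

1. There are a dimension and a distribution over $C^\infty$ convex–concave functions, each satisfying Assumption 1.1 and having a saddle point of norm at most $R$, with the following property. For any randomized method making $T$ calls to a local oracle, the output $z$ satisfies
$$\|F(z)\|\ge c_0\,\frac{LR^p}{T^{(3p-1)/2}}$$
with probability at least $1/2$. Here $c_0>0$ is an absolute constant.
2. For any $\delta>0$ and any deterministic method making $T$ calls, there are a bilinear problem with a saddle point of norm at most $R$ and an oracle satisfying Assumption 1.2 such that the output satisfies
$$\|F(z)\|\ge\frac{\delta R}{2(T+1)} .$$

Bilinear problems satisfy Assumption 1.1 for every $L$. Hence, as $\varepsilon\to0$, the deterministic oracle complexity under Assumptions 1.1 and 1.2 is
$$\tilde\Theta\Big(\frac{\delta R}\varepsilon+\Big(\frac{LR^p}\varepsilon\Big)^{2/(3p-1)}\Big).$$
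On this class, derivatives beyond the exact Jacobian can save at most a logarithmic factor.

## 5 Quasi-self-concordant generalization

The analysis of Algorithm 2 needs only a stability radius. It therefore also applies when this radius does not shrink with $\lambda$.

**Assumption 5.1.** For all $z\in Z$ and $h,w\in\mathbb R^d$, $\ |\langle S'(z)[h]w,w\rangle|\le M\|h\|\langle S(z)w,w\rangle$.

An example is $f(x,y)=f_1(x)+\langle y,Bx\rangle-f_2(y)$, with logistic or log-sum-exp functions $f_1,f_2$ and an arbitrary matrix $B$.

**Theorem 5.2.** Let Assumption 5.1 hold, let $\delta=0$, and let $0<\varepsilon\le\|F(z_0)\|$. With $G$ as in Algorithm 2, set
$$\Lambda=\log\Big(2+MR+\frac{\|F(z_0)\|+GR}\varepsilon\Big).$$
With the parameters of Appendix F, Algorithm 2 finds a point of residual at most $\varepsilon$ using $O\big((1+MR)^{2/3}\Lambda^2\big)$ oracle calls.

The exponent $2/3$ is the one obtained for minimization by Carmon et al. (2020).

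## 6 Strongly monotone case

**Assumption 6.1.** For some $\mu>0$ and all $z,z'\in Z$, $\ \langle F(z)-F(z'),z-z'\rangle\ge\mu\|z-z'\|^2$.

We restart the method. Let $u_0=z_0$ and $R_s=2^{-s}R$. Obtain $u_{s+1}$ by running Algorithm 2 from $u_s$, with radius $R_s$ and parameters (4), for
$$N_s=\Big\lceil\max\Big\{\frac{480\,\delta}\mu,\ \Big(\frac{48LR_s^{p-1}}\mu\Big)^{2/(3p-1)}\Big\}\Big\rceil$$
iterations.

**Theorem 6.2.** Under Assumptions 1.1, 1.2 and 6.1, $\|u_s-z^*\|\le2^{-s}R$ for all $s$. The number of oracle calls needed to reach distance $\varepsilon\le R/2$ is
$$\tilde O\Big(\Big(1+\frac\delta\mu\Big)\log\frac R\varepsilon+\Big(\frac{LR^{p-1}}\mu\Big)^{2/(3p-1)}\Big).$$

In particular, the fixed accuracy $\delta=O(\mu)$ in the Jacobian suffices for every $\varepsilon$.

## 7 Conclusion

We determined, up to one logarithmic factor, the second-order complexity of monotone VIs with up to third-order smoothness, including its dependence on the Jacobian error.

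The result has some limitations. The method needs bounds on $L$, $R$ and $\delta$. Lemma 2.2 uses monotonicity at points outside $Z$, so operators that are monotone only on the feasible set are not covered. Operator values are assumed exact, and the optimal rate with noisy values is not settled here.

## Appendix A. Related work

The regularizer in (4) follows the design of Agafonov et al. (2024a): a constant part dominates the oracle error, and a scheduled part absorbs the remaining model error. Their reduction to a first-order lower bound underlies part 2 of Theorem 4.1. That part is essentially known (Ouyang & Xu, 2021; Agafonov et al., 2024b) and is included for completeness.

Lemma 2.2 applies the convexity argument of Nesterov (2021a) to $S$. The identity behind Lemma 2.3 is classical in proofs of Korn's inequality (Duvaut & Lions, 1976). Definition 2.1 adapts quasi-self-concordance (Bach, 2010). Self-concordant monotone operators were studied by Nesterov & Nemirovskii (1994), and Newton methods on balls of Hessian stability by Carmon et al. (2020).

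We claim no novelty for the outer loop. Its potential comes from anchored methods (Diakonikolas, 2020; Yoon & Ryu, 2021; Lee & Kim, 2021), and Zhang et al. (2026) attained the exponent $(3p-1)/2$ with oracles of order $p$. Fixing the schedule and bounding only the total inner work follows Kovalev & Gasnikov (2022). To our knowledge, inequality (2), Lemma 2.4, and the resulting second-order rates are new.

The chain in Appendix E is modeled on that of Chen et al. (2026a), who work on compact domains. Our upper bound needs monotonicity beyond the feasible set, so we construct a version that is smooth and convex–concave everywhere. The random rotation argument is standard (Woodworth & Srebro, 2017).

## Appendix B. On the intuition behind the algorithm

**The ball.** For a gradient field, $\nabla^2F$ is a fully symmetric tensor, and a bound like the first term of (2) suffices. For a general operator the second term is needed. It shows that an error in a direction of large curvature can produce a large force in a direction of small curvature. An unconstrained Newton step may follow this force far from the solution. The ball bounds the Euclidean factor $\|w\|$ in that term, which restores contraction.

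**The parameters.** The predictions satisfy $\sum_t t^2\|z_t-v_t\|^2=O(R^2)$. A typical prediction error near iteration $t$ is therefore $Rt^{-3/2}$. Lemma 2.2 makes balls of this size stable once $\lambda_t\ge L(Rt^{-3/2})^{p-1}$. Anchoring then gives a residual of order $\lambda_tR/t$.

## Appendix C. Proofs of Lemmas 2.2–2.4

**Proof of Lemma 2.2.** Assumption 1.1 gives
$$\|\nabla F(z+h)-\nabla F(z)-\nabla^2F(z)[h]\|\le L\|h\|^{p-1}. \tag{5}$$
For $\|h\|=\rho$, monotonicity at $z\pm h$ implies
$$0\preceq S(z\pm h)\preceq S(z)\pm S'(z)[h]+\lambda I .$$
This is the claim for $\|h\|=\rho$. The general case follows by linearity in $h$. ∎

**Proof of Lemma 2.3.** Put $\mathcal T(u,v,w)=\langle\nabla^2F(z)[u,v],w\rangle$, which is symmetric in $u$ and $v$. By the definition of $S$,
$$2\langle S'(z)[h]h,w\rangle=\mathcal T(h,h,w)+\mathcal T(h,w,h),\qquad\langle S'(z)[w]h,h\rangle=\mathcal T(h,w,h).$$
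Subtracting gives
$$\mathcal T(h,h,w)=2\langle S'(z)[h]h,w\rangle-\langle S'(z)[w]h,h\rangle .$$
The matrix $S'(z)[h]$ is symmetric, so Definition 2.1 implies $|\langle S'(z)[h]u,v\rangle|\le\rho^{-1}\|h\|\|u\|_z\|v\|_z$. Applying this bound to both terms proves (2). ∎

**Proof of Lemma 2.4.** Let $q=\exp(1/16)$. For $z\in Q$ and $u\ne0$, Definition 2.1 bounds the derivative of $\theta\mapsto\log\|u\|^2_{c+\theta(z-c)}$ by $r/\rho=1/16$ in absolute value. Hence
$$q^{-1}\|u\|_c^2\le\|u\|_z^2\le q\|u\|_c^2\qquad(z\in Q). \tag{6}$$

Set $h=z^\circ-w$ and $e=w^+-z^\circ$. Both have Euclidean norm at most $2r$. Test (3) with $z^\circ$, test the VI for $z^\circ$ with $w^+$, and add. This gives $\langle H(z^\circ)-m_w(w^+),e\rangle\ge0$, which rearranges to
$$\|e\|_w^2\le\langle F(z^\circ)-F(w)-\nabla F(w)h,e\rangle-\langle(J(w)-\nabla F(w))(h+e),e\rangle .$$

By Taylor's formula, (2) and (6), the first term on the right is
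$$\int_0^1(1-\theta)\langle\nabla^2F(w+\theta h)[h,h],e\rangle\,d\theta\le\frac{qr}\rho\big(2\|h\|_c\|e\|_c+\|h\|_c^2\big).$$
The second term is at most $(\delta/\lambda)(\|h\|_c\|e\|_c+\|e\|_c^2)$.

Since $q^{-1}\ge0.93$, $q/16\le0.07$ and $\delta/\lambda\le0.1$, we obtain
$$0.83\|e\|_c^2\le0.24\|h\|_c\|e\|_c+0.07\|h\|_c^2 .$$
If $\|h\|_c<2\|e\|_c$, the right side is less than $0.76\|e\|_c^2$, a contradiction. ∎

## Appendix D. Proof of Theorem 3.1

The argument has three parts:

- Lemma D.1 bounds the residual and the prediction errors of the outer loop.
- Lemma D.2 bounds the work of Algorithm 1 in terms of the prediction error.
- Theorem D.3 combines them for an arbitrary schedule.

Write $\mathcal F=F+\mathcal N_Z$. Call a pair $(z_t,g_t)$ *admissible* if
$$g_t\in\mathcal F(z_t),\qquad\|z_t-b_t+g_t/\lambda_t\|\le\tau_t. \tag{7}$$
Let $\hat z_t$ be the exact solution of $0\in\mathcal F(z)+\lambda_t(z-b_t)$, and put $d_t=\|\hat z_t-v_t\|$.

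**Lemma D.1.** If the pairs at iterations $1,\dots,t$ are admissible, then
$$A_t\|g_t\|\le3R,\qquad\sum_{s=1}^t\frac{\|z_s-v_s\|^2}{\alpha_s^2}\le2R^2,\qquad\|z_t-z_0\|\le4R .$$

**Proof.** Translate so that $z_0=0$. Define
$$P_t=A_tg_t,\qquad\tilde P_t=\frac{b_t-z_t}{\alpha_t},\qquad V_t=\langle P_t,z_t\rangle+\tfrac12\|P_t\|^2 .$$
Since $b_t=(1-\alpha_t)z_{t-1}$, we have
$$z_{t-1}+\tilde P_t=\frac{z_{t-1}-z_t}{\alpha_t},\qquad z_t+\tilde P_t=(1-\alpha_t)\frac{z_{t-1}-z_t}{\alpha_t}.$$
Using $(1-\alpha_t)A_t=A_{t-1}$, we get
$$\langle P_t,z_t+\tilde P_t\rangle-\langle P_{t-1},z_{t-1}+\tilde P_t\rangle=\frac{A_{t-1}}{\alpha_t}\langle g_t-g_{t-1},z_{t-1}-z_t\rangle\le0 .$$
The inequality holds by monotonicity for $t\ge2$, and because $A_0=0$ for $t=1$. Completing squares gives
$$V_t-V_{t-1}\le\tfrac12\|P_t-\tilde P_t\|^2-\tfrac12\|P_{t-1}-\tilde P_t\|^2 .$$

Here $\alpha_t(P_t-\tilde P_t)=z_t-b_t+g_t/\lambda_t$ and $\alpha_t(P_{t-1}-\tilde P_t)=z_t-v_t$. Also $V_0=0$ and $\sum_s\tau_s^2/\alpha_s^2\le R^2$. Summing therefore yields
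$$V_t+\frac12\sum_{s=1}^t\frac{\|z_s-v_s\|^2}{\alpha_s^2}\le\frac{R^2}2 .$$

On the other hand, $0\in\mathcal F(z^*)$ gives $\langle P_t,z_t\rangle\ge\langle P_t,z^*\rangle\ge-R\|P_t\|$. Thus $V_t\ge\frac12(\|P_t\|-R)^2-\frac12R^2$, and the first two claims follow.

Finally, (7) gives
$$\|z_t\|\le(1-\alpha_t)\|z_{t-1}\|+\alpha_t\|P_t\|+\tau_t\le(1-\alpha_t)\|z_{t-1}\|+4\alpha_tR,$$
and the third claim follows by induction. ∎

**Lemma D.2.** Suppose $d_t\le2R$ and $\|\hat z_t-z_0\|\le4R$. Then, at iteration $t$, Algorithm 1 returns an admissible pair after at most $1+2d_t^2/r_t^2$ passes.

**Proof.** We drop the index $t$. Consider a pass whose center satisfies $D:=\|c-\hat z\|\le d_t$. This holds for the first pass because projection onto $Z$ is nonexpansive. We show below that it persists.

The set $Q$ lies in $B(z_0,7R)$, so $\lambda I\preceq S(c)+\lambda I\preceq\kappa\lambda I$. By Lemma 2.4, both $w_{\ell-1}$ and $w_\ell$ are within Euclidean distance
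$$\zeta:=2^{1-\ell}\sqrt\kappa\,r\le\frac{r\min\{r,\tau\}}{12\kappa R} \tag{8}$$
of the solution $z^\circ$ on $Q$.

*Case 1: $\|w_\ell-c\|<r$.* The ball constraint in (3) is inactive, so $-m_{w_{\ell-1}}(w_\ell)\in\mathcal N_Z(w_\ell)$. Hence $g\in\mathcal F(w_\ell)$. Moreover,
$$\|g+\lambda(w_\ell-b)\|=\|F(w_\ell)-F(w_{\ell-1})-J(w_{\ell-1})(w_\ell-w_{\ell-1})\|\le2\zeta(2G+\delta)\le4\zeta\kappa\lambda\le\lambda\tau .$$
The returned pair is therefore admissible.

*Case 2: $\|w_\ell-c\|=r$.* Since $c\in Z$ is interior to the ball, $\mathcal N_Q=\mathcal N_Z+\mathcal N_{B(c,r)}$. Thus, for some $\theta\ge0$,
$$-\theta(z^\circ-c)\in H(z^\circ)+\mathcal N_Z(z^\circ).$$
If $\theta=0$, then $z^\circ=\hat z$. If $\theta>0$, monotonicity gives $\langle z^\circ-c,z^\circ-\hat z\rangle\le0$. In either case,
$$\|z^\circ-\hat z\|^2\le D^2-\|z^\circ-c\|^2\le D^2-(r-\zeta)^2 .$$
Using (8) and $r+D\le3R$, we conclude that
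$$\|w_\ell-\hat z\|^2\le D^2-(r-\zeta)^2+2\zeta D+\zeta^2=D^2-r^2+2\zeta(r+D)\le D^2-\frac{r^2}2 .$$
So the condition on the center persists, and Case 2 occurs at most $2d_t^2/r^2$ times. ∎

**Theorem D.3.** For any valid input to Algorithm 2, $\operatorname{res}(z_N)\le3R/A_N$. Iteration $t$ makes at most $1+512d_t^2/\rho_t^2$ passes, and
$$\sum_{t=1}^N\frac{d_t^2}{\alpha_t^2}\le6R^2. \tag{9}$$

**Proof.** Suppose the first $t-1$ pairs are admissible. The exact pair $(\hat z_t,\lambda_t(b_t-\hat z_t))$ is admissible too. Applying Lemma D.1 with this pair at iteration $t$ gives $d_t\le\sqrt2\alpha_tR\le2R$ and $\|\hat z_t-z_0\|\le4R$.

Lemma D.2 now shows that the computed pair is admissible and bounds the number of passes. By induction all pairs are admissible, and Lemma D.1 gives the residual bound.

The operator $I+\mathcal F/\lambda_t$ is 1-strongly monotone, so (7) implies $\|z_t-\hat z_t\|\le\tau_t$. Hence $d_t\le\|z_t-v_t\|+\tau_t$. By Minkowski's inequality, the sum in (9) is at most $(\sqrt2+1)^2R^2\le6R^2$. ∎

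**Proof of Theorem 3.1.** *The input is valid.* Lemma 2.2 shows that $\rho_t$ is a stability radius for $\lambda_t$. To check $G$, apply Lemmas 2.2 and 2.3 at $z_0$ with $\rho=R$ and $\lambda=LR^{p-1}$. This gives
$$\|\nabla^2F(z_0)\|\le\frac3R\big(\|\nabla F(z_0)\|+LR^{p-1}\big).$$
By (5), on $B(z_0,7R)$ we then have $\|\nabla F\|\le22\|\nabla F(z_0)\|+70LR^{p-1}\le G$.

*Residual.* For $s\le t$, we have $\lambda_t\le\lambda_s\le(t/s)^3\lambda_t$. Summing reciprocals gives
$$\frac t{4\lambda_t}\le A_t\le\frac t{\lambda_t},\qquad\frac1t\le\alpha_t\le\frac4t .$$
Theorem D.3 yields $\operatorname{res}(z_N)\le12R\lambda_N/N$, which is the stated bound.

*Oracle calls.* Since $\alpha_t^2/\rho_t^2\le16t/R^2$, inequality (9) gives $\sum_{t\le N}d_t^2/\rho_t^2\le96N$. There are therefore $O(N)$ passes in total. A pass at iteration $t$ uses at most $\ell_t+1$ calls, and
$$\kappa_t\le1+t^3G/\lambda_1,\qquad R/r_t=16t^{3/2},\qquad R/\tau_t\le t(t+1).$$
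Thus $\ell_t=O(\log(1+N+\|J(z_0)\|/\lambda_1))$. ∎

## Appendix E. Proof of Theorem 4.1

Here $C$ denotes an absolute constant that may change from line to line. Fix a $C^\infty$ function $\eta:\mathbb R\to[0,1]$ with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$. Define convex functions $\phi$ and $\psi$, with zero value and derivative at $0$, by
$$\phi''(u)=|u|\,\eta(2|u|),\qquad\psi''(s)=|s|\,\eta(2|s|)\,(1-\eta(s-1)).$$
Both vanish on $[-\frac12,\frac12]$ and have bounded third and fourth derivatives.

**Lemma E.1.** There are absolute constants $K,u_*\ge1$ and a $C^\infty$ function $\chi(s,u)$ with the following properties:

- It is concave in $s$ and convex in $u$.
- It vanishes on $[-\frac12,\frac12]^2$, and its third and fourth derivatives are bounded.
- For $s\ge3$, $\ \chi(s,u)=su^2+K\phi(u)-K\psi(s)$ and $K\psi'(s)=u_*^2$.

**Proof.** Let
$$\chi_0(s,u)=su^2\Big[(1-\eta(|u|))\,\eta(s)+\eta(|u|)\big(1-\eta(-s/|u|)\big)\Big],$$
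where the second summand is zero for $|u|\le1$. This function is smooth, vanishes on $[-1,1]^2$, and equals $su^2$ for $s\ge2$.

Outside $[-4,2]\times[-2,2]$ it equals $su^2(1-\eta(-s/|u|))$, which is homogeneous of degree 3 and smooth away from the origin. Its third and fourth derivatives are therefore bounded. Consequently $\|\nabla^2\chi_0\|\le C_0(|s|+|u|)$ for an absolute constant $C_0\ge1$.

We have $\partial_u^2\chi_0\ge0$ whenever $|u|\le1$, $s\ge2$, or $s\le-2|u|$. At all other points, $|s|\le2|u|$ and $\phi''(u)=|u|$. Thus $\partial_u^2\chi_0\ge-3C_0\phi''(u)$ everywhere.

Similarly, $\partial_s^2\chi_0$ can be nonzero only if $1<s<2$ and $|u|<2$, or if $s<-|u|<-1$. In both cases, $|u|\le2|s|$ and $\psi''(s)=|s|$. Thus $\partial_s^2\chi_0\le3C_0\psi''(s)$ everywhere.

Take $K=3C_0$ and $\chi=\chi_0+K\phi(u)-K\psi(s)$. For $s\ge3$, $\psi'$ is a constant of at least $\int_1^2s\,ds>1$, which defines $u_*$. ∎

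**The hard function.** Let $n=2(T+1)$, and let $e_1,\dots,e_n\in\mathbb R^d$ be orthonormal. For $x,y\in\mathbb R^d$, write $x_i=\langle e_i,x\rangle$, $y_i=\langle e_i,y\rangle$, and $x_{n+1}=0$. Set
$$h(x,y)=\sum_{i=1}^n\chi(y_i,x_i-x_{i+1}),\qquad\beta=2nu_*+K\phi'(u_*),\qquad\Gamma=4u_*n^{3/2}.$$
To handle queries of large norm, put $\vartheta(x)=1-\eta(\|x\|/\Gamma)$ and $P(x)=\Gamma^3\phi(\|x\|/\Gamma)$, and define
$$\tilde f(x,y)=\vartheta(x)\vartheta(y)h(x,y)-\beta x_1+K'P(x)-K'P(y).$$
Let $\tilde F=(\nabla_x\tilde f,-\nabla_y\tilde f)$.

**Lemma E.2.** For a sufficiently large absolute constant $K'\ge K$, the following hold.

1. The function $\tilde f$ is convex–concave, its third and fourth derivatives have norm at most $C$, and it has a saddle point of norm at most $\Gamma$.
2. If $\max\{\|x\|,\|y\|\}>2\Gamma$, or if $|x_i|<\frac14$ for all $i>n/2$, then $\|\tilde F(x,y)\|\ge\sqrt n/C$.

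**Proof.** *Part 1.* The linear map $(x,y)\mapsto(y_i,x_i-x_{i+1})_{i\le n}$ has norm at most 2. Since $\sum_i|a_i|^j\le(\sum_i|a_i|^2)^{j/2}$, Lemma E.1 gives $\|\nabla^jh\|\le C$ for $j=3,4$. As $h$ vanishes near the origin, also $\|\nabla^jh(z)\|\le C\|z\|^{3-j}$ for $j\le3$.

The cutoff $\vartheta(x)\vartheta(y)$ is supported where $\|x\|,\|y\|\le2\Gamma$, and its $j$-th derivative is $O(\Gamma^{-j})$. By the product rule, the first term of $\tilde f$ has Hessian $O(\Gamma)$ and bounded third and fourth derivatives. The third and fourth derivatives of $P$ are bounded as well.

Where $\|x\|\le\Gamma$, the $x$-Hessian of the first term is $\vartheta(y)\nabla_{xx}^2h\succeq0$, and $P$ is convex. Where $a=\|x\|/\Gamma\ge1$, the eigenvalues of $\nabla^2P$ are $\Gamma\phi''(a)$ and $\Gamma\phi'(a)/a$, both at least $\Gamma\phi'(1)>0$. Hence $\tilde f$ is convex in $x$ for large $K'$. The same argument gives concavity in $y$.

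Define $z^*=(x^*,y^*)$ by
$$x^*=u_*\sum_{i=1}^n(n+1-i)e_i,\qquad y^*=n\sum_{i=1}^ne_i .$$
Both vectors have norm at most $\Gamma/4$. On the set $\|x\|,\|y\|\le\Gamma/2$, we have $\tilde f=h-\beta x_1$. Since $\partial_s\chi(n,u_*)=0$ and $\partial_u\chi(n,u_*)=\beta$, the gradient vanishes at $z^*$.

*Part 2.* If $\max\{\|x\|,\|y\|\}>2\Gamma$, the first term of $\tilde f$ vanishes near $z=(x,y)$. Then
$$\|\tilde F(z)\|\ge K'\Gamma^2\phi'(2)-\beta\ge24Ku_*^2n^3-2nu_*-Ku_*^2/2\ge\sqrt n .$$

Otherwise, let $z'=z^*+(z-z^*)/9$. Then $\|x'\|$, $\|y'\|$ and $\|z'-z^*\|$ are all at most $\Gamma/2$. Monotonicity and convexity–concavity give
$$\frac\Gamma2\|\tilde F(z)\|\ge\langle\tilde F(z),z'-z^*\rangle\ge\langle\tilde F(z'),z'-z^*\rangle\ge\tilde f(x',y^*)-\tilde f(x^*,y^*).$$
On $\|x\|\le\Gamma/2$, the function $\tilde f(\cdot,y^*)$ is $n\sum_i(x_i-x_{i+1})^2$ plus a convex function, and it is stationary at $x^*$. The last difference is therefore at least
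$$\frac n{81}\sum_{i=1}^n(x_i-x_{i+1}-u_*)^2\ge\frac n{81}\cdot\frac n2\cdot\frac14 .$$
Since $\Gamma=4u_*n^{3/2}$, the claim follows. ∎

**Proof of Theorem 4.1, part 1.** Choose the frame $e_1,\dots,e_n$ uniformly at random, with $d\ge n+256n^2\Gamma^2$. Fix the random seed of the method, and regard its output as query $T+1$.

Let $\tilde f_t$ be $\tilde f$ with the terms $i\ge t$ removed from $h$. It depends only on $e_1,\dots,e_t$. Consider a simulated run in which query $t$ is answered using $\tilde f_t$. In this run, query $t$ depends only on $e_1,\dots,e_{t-1}$. Given these vectors, each $e_i$ with $i\ge t$ is uniform on the unit sphere of their orthogonal complement.

If query $t$ has $\|x\|,\|y\|\le2\Gamma$, Chebyshev's inequality bounds each of $\Pr(|x_i|\ge\frac14)$ and $\Pr(|y_i|\ge\frac14)$ by $64\Gamma^2/(d-n)$. By a union bound, with probability at least $1/2$, every query $t\le T+1$ satisfies
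$$\max\{\|x\|,\|y\|\}>2\Gamma\qquad\text{or}\qquad|x_i|,|y_i|<\tfrac14\ \text{ for all }i\ge t .$$

In either case, $\tilde f=\tilde f_t$ near query $t$. By induction, the actual run coincides with the simulated one. Lemma E.2 then gives $\|\tilde F\|\ge\sqrt n/C$ at the output.

It remains to rescale. The map $\nabla^2\tilde F$ is bounded and Lipschitz, so it is $(p-2)$-Hölder with an absolute constant $C_1$. Put
$$\omega=R/\Gamma,\qquad f(z)=\frac L{C_1}\,\omega^{p+1}\tilde f(z/\omega).$$
Then $f$ satisfies Assumption 1.1 and has a saddle point of norm at most $R$. The residual bound becomes
$$\frac{L\omega^p\sqrt n}{CC_1}\ge c_0\frac{LR^p}{T^{(3p-1)/2}}.\qquad∎$$

**Proof of Theorem 4.1, part 2.** Let $n=T+1$, $d=3n$, and $\beta=\delta R/(2\sqrt n)$. With coordinates as above, take
$$f(x,y)=\frac\delta2\sum_{i=1}^ny_i(x_i-x_{i+1})-\beta x_1 .$$
The point $x=0$, $y=(2\beta/\delta)\sum_ie_i$ is a saddle point of norm $R$. Since $\|\nabla F\|\le\delta$, the oracle may always return $J=0$.

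After query $t$, choose the unit vector $e_t$ orthogonal to $e_1,\dots,e_{t-1}$ and to both blocks of queries $1,\dots,t$. Query $t$ then has $x_i=y_i=0$ for all $i\ge t$. Its answer depends only on $e_1,\dots,e_t$, so the construction is consistent.

Treating the output as query $n$, we have $y_n=0$ there. Therefore
$$\sum_{i=1}^n\langle\nabla_xf,e_i\rangle=\frac\delta2y_n-\beta=-\beta,$$
and $\|F\|\ge\beta/\sqrt n=\delta R/(2n)$. ∎

## Appendix F. Proofs of Theorems 5.2 and 6.2

**Proof of Theorem 5.2.** Set
$$\rho_t=\rho=\frac R{1+MR},\qquad\alpha=\frac1{2(1+MR)^{2/3}},\qquad A_t=\frac{\rho\,(1-\alpha)^{1-t}}{\|F(z_0)\|}\quad(t\ge1),$$
and let $\lambda_t=1/(A_t-A_{t-1})$. By Assumption 5.1, $\rho$ is a stability radius for every $\lambda>0$. Also $\alpha_t=\alpha$ for $t\ge2$.

Stop at the first $N$ with $A_N\ge3R/\varepsilon$. Then $N=O(\Lambda/\alpha)$ and $A_N\le6R/\varepsilon$, and Theorem D.3 gives $\operatorname{res}(z_N)\le\varepsilon$.

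At the first iteration $b_1=v_1=z_0$, so strong monotonicity of $I+A_1\mathcal F$ gives $d_1\le A_1\|F(z_0)\|=\rho$. For the remaining iterations, (9) gives
$$\sum_{t\ge2}\frac{d_t^2}{\rho^2}\le6\alpha^2(1+MR)^2=\tfrac32(1+MR)^{2/3}.$$
The total number of passes is thus $O((1+MR)^{2/3}\Lambda)$. Finally,
$$\kappa_t\le1+6GR/\varepsilon,\qquad R/r_t=16(1+MR),\qquad R/\tau_t\le(N+1)/\alpha,$$
so each pass uses $O(\Lambda)$ calls. ∎

**Proof of Theorem 6.2.** Suppose $\|u_s-z^*\|\le R_s$. Corollary 3.2 with $\varepsilon=\mu R_s/2$ gives $\operatorname{res}(u_{s+1})\le\mu R_s/2$. By strong monotonicity,
$$\|u_{s+1}-z^*\|\le\operatorname{res}(u_{s+1})/\mu\le R_{s+1}.$$

Hence $\lceil\log_2(R/\varepsilon)\rceil$ restarts suffice. In the sum of the $N_s$, the terms containing $L$ form a geometric series with ratio at most $2^{-2/5}$. The other terms contribute $O(1+\delta/\mu)$ per restart. Theorem 3.1 converts this iteration count into the stated number of oracle calls. ∎
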